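\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\supp}{supp}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\mb{\mathbf}
\def\eps{\varepsilon}

\begin{document}

\title[Stanley's Decomposition Conjecture]{Stanley's Decomposition Conjecture and the Reciprocity of Linear Diophantine Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In his 1982 study of linear Diophantine systems, Stanley conjectured that a finitely generated multigraded module is a finite direct sum of free modules over graded polynomial subalgebras whose dimensions are at least the depth of the module. A supplementary clause, which asks for generators of degree one and became known as the Stanley depth conjecture, has been disproved. We prove the main assertion, for every algebra, grading and field. For a linear Diophantine system whose homogeneous solutions span a cone of dimension $d$, we also find the optimal result. The solution set is always a disjoint union of translated free monoids of rank at least $d-1$, and rank $d$ can be attained if and only if the reciprocal generating function has nonnegative coefficients.
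\end{abstract}
\maketitle

\section{Introduction}

Fix an integer matrix $A$ with $r$ rows and $n$ columns. For $\mb b\in\ZZ^r$, write $E(\mb b)$ for the set of all $\alpha\in\NN^n$ with
\begin{equation}\label{e-sys}
A\alpha=\mb b,
\end{equation}
and $\bar E(\mb b)$ for the set of solutions in $\PP^n$, where $\PP=\{1,2,\dots\}$. Let $d$ be the dimension of the cone $C=\{v\in\RR_{\ge0}^n: Av=\mb 0\}$. The series
\[
E(\mb x;\mb b)=\sum_{\alpha\in E(\mb b)}\mb x^\alpha,\qquad
\bar E(\mb x;\mb b)=\sum_{\alpha\in\bar E(-\mb b)}\mb x^\alpha
\]
are rational functions. The system is said to have the \emph{R-property} if $E(\mb x^{-1};\mb b)=(-1)^{n-r}\bar E(\mb x;\mb b)$. Stanley's monster reciprocity theorem \cite{St74} and its generalization by Xin \cite{Xin} give sufficient conditions for this property. Formulas for the error term appear in \cite{St82,Xin}.

The most direct explanation that a reciprocity law can have is a suitable \emph{free decomposition}. By this we mean a finite disjoint union
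\begin{equation}\label{e-free}
E(\mb b)=\bigsqcup_i\,(\delta_i+\NN v_{i1}+\dots+\NN v_{it_i}),
\end{equation}
where $v_{i1},\dots,v_{it_i}\in E(\mb 0)$ are linearly independent for each $i$. It expresses $E(\mb x;\mb b)$, with no signs, as a sum of terms $\mb x^{\delta_i}/\prod_j(1-\mb x^{v_{ij}})$. If all the \emph{ranks} $t_i$ equal $d$, then every term acquires the same sign under $\mb x\mapsto\mb x^{-1}$. Stanley \cite[Section~5]{St82} found such a decomposition for $\mb b=\mb 0$. For general $\mb b$ smaller ranks cannot be avoided, and he proposed that the depth of the module spanned by $E(\mb b)$ is always attainable. He put this in the following general form \cite[Conjecture~5.1]{St82}.

\begin{conj}[Stanley]\label{c-stanley}
Let $k$ be a field, let $R$ be a finitely generated commutative $\NN^n$-graded $k$-algebra with $R_0=k$, and let $M$ be a finitely generated $\ZZ^n$-graded $R$-module. Then there are finitely many homogeneous elements $\eta_i\in M$ and subalgebras $S_i\subseteq R$, each generated by algebraically independent homogeneous elements, such that
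\[
M=\bigoplus_i\eta_iS_i
\]
as a vector space, $\eta_iS_i$ is free of rank one over $S_i$, and $\dim S_i\ge\depth M$.
\end{conj}

Stanley added a supplementary clause: if $k$ is infinite and $R$ is generated in degree one for some specialization of the grading to $\NN$, then the generators of the $S_i$ can be taken of degree one. For a finely graded polynomial ring this forces them to be variables, and gives what is now called the Stanley depth conjecture. Duval, Goeckner, Klivans and Martin \cite{DGKM} disproved the supplementary clause. Their example does not bear on Conjecture~\ref{c-stanley} itself, which allows generators of any degree, as \eqref{e-free} does.

Conjecture~\ref{c-stanley} was known for $n=1$ \cite{Rees,BG}, for homogeneous Diophantine systems \cite{St82}, and for various finely graded modules that satisfy the supplementary clause; see for instance \cite{Apel,BKU,HSY,Pop}. To our knowledge it has remained open even for \eqref{e-sys}. Our main result settles it.

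\begin{thm}[Decomposition Theorem]\label{t-main}
Conjecture~\ref{c-stanley} is true.
\end{thm}

For Diophantine systems the method gives much more than the depth bound. It determines the best possible rank, and the answer is governed by reciprocity. Let $E^*(\mb x;\mb b)$ be the expansion of the rational function $(-1)^dE(\mb x^{-1};\mb b)$ in $\QQ[[\mb x]][\mb x^{-1}]$.

\begin{thm}\label{t-dio}
For every $A$ and $\mb b$, the set $E(\mb b)$ has a free decomposition with all ranks at least $d-1$. It has one with all ranks equal to $d$ if and only if every coefficient of $E^*(\mb x;\mb b)$ is nonnegative.
\end{thm}

The proof for $n=1$ rests on a homogeneous system of parameters, which seldom exists when $n>1$. We replace it with two steps. The first is algebraic. Elliott's reduction \cite{Mac}, which Xin \cite[Section~6]{Xin} applies to generating functions, can be lifted to a degeneration of modules that does not lower the depth. Together with a second degeneration, it reduces the conjecture to the squarefree modules of Yanagawa \cite{Yan}. The second step is geometric. We tile a squarefree module by cubes of charge $0$, $1$ or $-1$, and then cancel each negative cube against a positive one. The cubes are handles in the sense of piecewise linear topology, and they are close to the Morse tiles of Salepci and Welschinger \cite{SW,Wel}. The cancellation is modelled on that of the zeros of a vector field; compare Asimov's round handles \cite{Asi}.

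Section~2 carries out the reduction, and Section~3 the cancellation. We prove Theorem~\ref{t-main} in Section~4. Section~5 contains examples and consequences of the two theorems, and Section~6 proves Theorem~\ref{t-dio}.

\section{Decompositions in Terms of Squarefree Modules}

All algebras and modules are as in Conjecture~\ref{c-stanley}, but $n$ is allowed to vary. The depth of $M$ is the least $p$ with $H^p_{\mathfrak m}(M)\ne0$, where $\mathfrak m$ is the homogeneous maximal ideal. The zero module has infinite depth. We use \cite{BS,BH} for standard facts on local cohomology.

\begin{dfn}
A module $M$ is \emph{$t$-decomposable} if there are finitely many homogeneous $\eta_i\in M$ and homogeneous $\theta_{i1},\dots,\theta_{it_i}\in R$, with $t_i\ge t$, such that the family of all products $\eta_i\theta_{i1}^{u_1}\cdots\theta_{it_i}^{u_{t_i}}$ is a $k$-basis of $M$.

We say that $M$ \emph{reduces to} finitely many modules $M_j$, possibly over other algebras, if $\depth M_j\ge\depth M$ for all $j$, and $M$ is $t$-decomposable whenever all the $M_j$ are.
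\end{dfn}

Theorem~\ref{t-main} says that a module of depth at least $t$ is $t$-decomposable. Reduction is transitive. Shifting the grading is a reduction, and so is passing to the summands of a direct sum. So is restriction of scalars along a graded homomorphism $P\to R$ that makes $R$ finite over $P$.

Fix $i\ne j$. For $a\in\ZZ^n$ put
\[
\lambda(a)=a_i-a_j,\qquad a'=(a-\mu e_i-\mu e_j,\ \mu)\in\ZZ^{n+1},\quad\text{where }\mu=\min(a_i,a_j).
\]
The map $a\mapsto a'$ is injective, and it is additive on each of the half-spaces $\lambda\ge0$ and $\lambda\le0$. Given $N\ge1$, define an $\NN^{n+1}$-graded algebra $R'$ as follows. It is the sum of the $R_a$ with $N\mid\lambda(a)$, where $R_a$ is placed in degree $a'$. Elements of $R_a$ and $R_b$ multiply as in $R$ if $\lambda(a)\lambda(b)\ge0$, and have product zero otherwise.

\begin{lem}\label{l-elliott}
For a suitable $N$, the module $M$ reduces to modules over $R'$.
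\end{lem}

\begin{proof}
Let the subscript $[\ell]$ denote the sum of the components with $\lambda(a)=\ell$, and put $B=R_{[0]}$. By Gordan's lemma, $B$ is finitely generated, say by a list $\mb w$ of homogeneous elements of nonzero degree. Likewise $\bigoplus_{\ell\ge0}R_{[\ell]}=B[\mb y]$ and $\bigoplus_{\ell\le0}R_{[\ell]}=B[\mb z]$, for finite lists $\mb y$ and $\mb z$ of homogeneous elements with $\lambda>0$ and $\lambda<0$ respectively. For every $c$, the modules $\bigoplus_{\ell\ge c}M_{[\ell]}$ and $\bigoplus_{\ell\le c}M_{[\ell]}$ are finitely generated over these two rings.

For $\ell\ge0$, the \v Cech complex $\check C(\mb y;M)_{[\ell]}$ does not change if $M$ is replaced with $\bigoplus_{h\ge0}M_{[h]}$. The symmetric statement holds for $\mb z$. Hence Serre's vanishing theorem gives $\ell_0\ge1$ such that
\begin{equation}\label{e-serre}
\check C(\mb y;M)_{[\ell]}\ \text{ and }\ \check C(\mb z;M)_{[-\ell]}\ \text{ are exact for all }\ell\ge\ell_0 .
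\end{equation}

Take $N=2\ell_0$. For $-\ell_0\le c<\ell_0$ let $M^c$ be the sum of the $M_{[\ell]}$ with $\ell\equiv c\pmod N$, where $M_b$ is placed in degree $(b-ce_i)'$. Let $R_a\subseteq R'$ act on $M_b$ as before if $\lambda(a)(\lambda(b)-c)\ge0$, and by zero otherwise. This action and the product of $R'$ are associative: in either bracketing, a triple product is retained exactly when no two of the three relevant numbers have opposite signs. By the first paragraph, $R'$ and $M^c$ are finitely generated. Homogeneous elements for the new grading are homogeneous for the old one, and a nonzero new product of homogeneous elements equals the old product. So $t$-decompositions of the $M^c$ together form a $t$-decomposition of $M$.

It remains to compare depths. The \v Cech complex on $\mb w,\mb y^N,\mb z^N$ computes the local cohomology of both $M$ and $M^c$. In $\check C(\mb y^N,\mb z^N;M)$, consider the terms in which some $y$ and some $z$ are both inverted. They form a subcomplex. On each of them an element $y^pz^q$ of the ideal $(\mb w)B$ acts invertibly, so this subcomplex becomes exact after tensoring with $\check C(\mb w;B)$. Therefore $H^*_{\mathfrak m}(M)$ is the local hypercohomology, with respect to $\mb w$, of the quotient complex of $B$-modules
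\[
\mathcal K(M)=\bigl[\,M\longrightarrow\check C^{\ge1}(\mb y;M)\oplus\check C^{\ge1}(\mb z;M)\,\bigr].
\]
The same holds for $M^c$, where the discarded terms are zero.

Let $\ell\equiv c\pmod N$. A localization at a product of $y$'s depends only on the components with large $\lambda$, and symmetrically for the $z$'s. Thus $\mathcal K(M^c)_{[\ell]}$ has the same terms and maps as $\mathcal K(M)_{[\ell]}$, with one exception. The map from $M_{[\ell]}$ to the $\mb z$-summand is replaced with zero if $\ell>c$, and the map to the $\mb y$-summand is replaced with zero if $\ell<c$. If $\ell>c$ then $\ell\ge\ell_0$, and by \eqref{e-serre} both complexes are quasi-isomorphic to their common subcomplex $\check C^{\ge1}(\mb z;M)_{[\ell]}$. The case $\ell<c$ is symmetric. So each local cohomology group of $M^c$ is a direct summand of the corresponding group of $M$.
\end{proof}

Call a graded polynomial ring \emph{axial} if the degree of each variable lies on a coordinate axis.

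\begin{lem}\label{l-axial}
Every module reduces to modules over axial polynomial rings.
\end{lem}

\begin{proof}
Begin with the fan of faces of $\RR^n_{\ge0}$. An \emph{Elliott step} on a simplicial fan is the stellar subdivision at $v_i+v_j$, where $v_i,v_j$ are the ray generators of a two-dimensional cone. Suppose that $\Sigma$ is obtained by a sequence of such steps, and apply Lemma~\ref{l-elliott} at each step. By induction, $M$ reduces to modules over algebras $\tilde R$ of the following kind. The algebra $\tilde R$ is a sum of components $R_a$, including all those with $a\in N\NN^n$ for some $N$. The new degree of $R_a$ lists the coefficients of $a$ with respect to the ray generators of a cone of $\Sigma$ containing it. Two components multiply as in $R$ if their degrees lie in a common cone, and have product zero otherwise.

Elliott steps can make any linear form $\varphi$ weakly of one sign on each cone. This is classical \cite{Mac,DP}, and we recall the argument. Among the two-dimensional cones with $\varphi(v_i)>0>\varphi(v_j)$, subdivide one for which $\varphi(v_i)-\varphi(v_j)$ is largest. We have $\varphi(v_j)<\varphi(v_i+v_j)<\varphi(v_i)$, and every neighbor of the new ray lay in a common cone with $v_i$ and $v_j$. So each new cone of this type has a smaller difference. For integral $\varphi$ the process therefore stops.

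Let $x_1,\dots,x_s$ be homogeneous generators of $R$, of nonzero degrees $g_1,\dots,g_s$. Apply the previous paragraph to the inequalities defining the cones spanned by subsets of the $g_h$. We obtain $\Sigma$ such that each of these cones is a union of cones of $\Sigma$.

The algebra $\tilde R$ is spanned by monomials $\mb x^u$. Let $a=\sum u_hg_h$ lie in the relative interior of $\sigma\in\Sigma$. A vertex of the polytope $\{u'\ge0:\sum u'_hg_h=a\}$ is supported on linearly independent $g_h$, whose cone contains $a$ and hence contains $\sigma$. So the vertex is a sum of nonnegative rational vectors whose degrees lie on rays of $\sigma$. The same is then true of $u$. After clearing denominators, some power of $\mb x^u$ is a product in $\tilde R$ of elements whose new degrees lie on coordinate axes. Hence $\tilde R$ is finite over an axial polynomial ring.
\end{proof}

The second degeneration separates variables on the same axis. It selects a residue class of degrees that avoids a torsion submodule, a device reminiscent of the Hartshorne--Peskine--Szpiro construction of graded Cohen--Macaulay modules.

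\begin{lem}\label{l-split}
A module over an axial polynomial ring reduces to modules over axial polynomial rings with at most one variable on each axis.
\end{lem}

\begin{proof}
We use induction on the number of variables minus the number of occupied axes. Suppose that the variables on the first axis are $z_1,\dots,z_p$, with $p\ge2$. By prime avoidance there is a nonzero homogeneous $\theta\in k[z_1,\dots,z_p]$, of degree $e>0$, which lies in no associated prime of $M$ except those containing every $z_h$. Extend $\theta$ to a homogeneous system of parameters of $k[z_1,\dots,z_p]$ and restrict scalars. We may then assume that $\theta=z_1$.

The $\theta$-power torsion of $M$ is killed by a power of $(z_1,\dots,z_p)$. So only finitely many values of $a_1$ occur among its degrees $a$. Choose a common multiple $N$ of the degrees of the $z_h$ such that $N/e$ exceeds the number of these values. Put $\Theta=\theta^{N/e}$. Let $B$ be generated by the powers of $z_2,\dots,z_p$ of degree $N$ and by the variables on the other axes. Over $B[\Theta]$, the module $M$ is the direct sum of the modules $M^c=\bigoplus_{a_1\equiv c\ (N)}M_a$. It suffices to treat $L=M^c$.

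For some $j$ with $0\le j<N/e$, the module $M^{c-je}$ has no $\theta$-power torsion. Put $F=\theta^jM^{c-je}\cong M^{c-je}$. Then $\Theta L\subseteq F\subseteq L$, the element $\Theta$ is a nonzerodivisor on $F$, and both $L$ and $F$ have depth at least $\depth M$. Form
\[
G=L/F\ \oplus\ F/\Theta F\ \oplus\ \Theta F/\Theta^2F\ \oplus\cdots .
\]
This is a finitely generated module over a polynomial ring $B[u]$, where $u$ acts through $\Theta$ and maps each summand to the next. Number the summands by $s=0,1,\dots$, and give the degree $a$ part of the $s$th summand the new degree $(a-sNe_1,s)$. Then $B[u]$ is axial, with $u$ alone on a new axis, so the induction hypothesis applies to $G$. A $t$-decomposition of $G$ lifts to $L$: choose homogeneous representatives of the $\eta_i$, and replace $u$ with $\Theta$. The lifted products form a basis because the filtration of $L$ is finite in each degree.

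For the depth, consider the \v Cech complex $[G\to G_u]$ one value of $s$ at a time. It is exact for $s\ge1$. For $s=0$ and $s<0$ it equals, respectively,
\[
[\,L/F\xrightarrow{\ \Theta\ }F/\Theta F\,]\qquad\text{and}\qquad[\,0\to F/\Theta F\,].
\]
Over $B[\Theta]$ these are quasi-isomorphic to $[L\xrightarrow{\Theta}F]$ and $[F\xrightarrow{\Theta}F]$, in cohomological degrees $0$ and $1$. Their local hypercohomology thus vanishes below $\depth M$. Since $\Theta$ kills the terms of the displayed complexes, this hypercohomology can equally be computed over $B$. Hence $\depth G\ge\depth M$.
\end{proof}

Write $[n]=\{1,\dots,n\}$. A \emph{squarefree module} \cite{Yan} consists of finite dimensional vector spaces $M_\sigma$, for $\sigma\subseteq[n]$, and compatible linear maps $M_\tau\to M_\sigma$, for $\tau\subseteq\sigma$. It is a graded $k[x_1,\dots,x_n]$-module, with $\deg x_i=e_i$, whose component of degree $a\in\NN^n$ is $M_{\supp a}$.

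\begin{prop}\label{p-sqf}
Every module reduces to squarefree modules.
\end{prop}

\begin{proof}
By Lemmas~\ref{l-axial} and~\ref{l-split} we may assume that there is exactly one variable on each axis, after adding variables that act as zero. Shift $M$, and choose a common multiple $N$ of the degrees of the variables, so that the generators and relations of $M$ have degrees in $[0,N)^n$. Let $X_i$ be the power of the $i$th variable of degree $Ne_i$. Then $X_i:M_a\to M_{a+Ne_i}$ is bijective whenever $a_i\ge N$. So for each integer vector $c\in[0,N)^n$, the summand $\bigoplus_{u\in\NN^n}M_{c+Nu}$ is squarefree over $k[X_1,\dots,X_n]$.
\end{proof}

The \v Cech complex of a squarefree module is exact in degree $a$ if some $a_i>0$. Otherwise its degree $a$ part is the complex $\mathcal C_\tau$, where $\tau=\supp a$ and
\[
\mathcal C_\tau^{\,p}=\bigoplus_{\sigma\supseteq\tau,\ |\sigma|=p}M_\sigma .
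\]
Therefore
\begin{equation}\label{e-depth}
\depth M\ge t\iff H^p(\mathcal C_\tau)=0\ \text{ for all $\tau$ and all }p<t.
\end{equation}
The \emph{link} of $v\in[n]$ is the squarefree module $M^v$ on $[n]\setminus\{v\}$ given by $M^v_\sigma=M_{\sigma\cup\{v\}}$. By \eqref{e-depth}, $\depth M^v\ge\depth M-1$.

\section{Frames of Squarefree Modules}

In this section and the next, $d$ is an arbitrary nonnegative integer. A \emph{half-open $d$-cone} is a set
\[
K=\Bigl\{\sum_{j=1}^dc_jv_j:\ c_j\ge0\text{ for all }j,\ \ c_j>0\text{ for }j\in J\Bigr\},
\]
where $v_1,\dots,v_d$ are linearly independent and $J\subseteq[d]$. It is \emph{rational} if the $v_j$ can be taken integral. Part (a) of the next lemma is well known; see \cite{KV}.

\begin{lem}\label{l-cones}
{\rm(a)} Let $K$ be a half-open $d$-cone, or the relative interior of a pointed polyhedral $d$-cone. Given a triangulation of $\bar K$, one can partition $K$ into half-open $d$-cones whose closures are the maximal cones of the triangulation.

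{\rm(b)} Given finitely many half-open cones in $\RR^n_{\ge0}$, some support-preserving homeomorphism of $\RR^n_{\ge0}$ takes each of them to a finite disjoint union of rational half-open cones of the same dimension.
\end{lem}

\begin{proof}
(a) There is a generic $u$ in the span of $K$ such that $x\in K$ if and only if $x+\eps u\in\bar K$ for all small $\eps>0$. Assign $x$ to the maximal cone containing $x+\eps u$.

(b) Triangulate the orthant so that the closures of the given cones are subcomplexes, and apply (a). Move each ray to a nearby rational ray with the same support. A sufficiently small move gives an isomorphic triangulation. Take the induced homeomorphism that is linear on each cone.
\end{proof}

Let $M$ be squarefree, and put $M_x=M_{\supp x}$ for $x\in\RR^n_{\ge0}$. A \emph{section} over $Z\subseteq\RR^n_{\ge0}$ assigns to each $x\in Z$ a vector $s(x)\in M_x$, so that $s(y)$ is the image of $s(x)$ for all $y\in Z$ close enough to $x$.

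\begin{dfn}
A \emph{frame} over a set $Y$ is a finite family of subsets $Z_i\subseteq Y$ with sections $s_i$ such that, for every $x\in Y$, the family $(s_i(x):x\in Z_i)$ is a basis of $M_x$. A \emph{$d$-frame} is a frame over $\RR^n_{\ge0}$ whose sets are half-open $d$-cones.
\end{dfn}

\begin{lem}\label{l-frame}
If $M$ has a $d$-frame, then it has one with rational cones, and $M$ is $d$-decomposable.
\end{lem}

\begin{proof}
The first claim follows from Lemma~\ref{l-cones}(b). The lattice points of a rational half-open cone form a finite disjoint union of sets $p+\NN v_1+\dots+\NN v_d$. If $q$ belongs to such a set and $s$ is a section over the cone, then $s(q)=\mb x^{q-p}s(p)$, as one sees by following the segment from $p$ to $q$. So the elements $s(p)$ and the monomials $\mb x^{v_j}$ give a decomposition.
\end{proof}

We shall build frames over the simplex $X=\{x\in\RR^n_{\ge0}:\sum x_i=1\}$. Two standard facts of piecewise linear (PL) topology are needed \cite[Chapter~3]{RS}. All balls, embeddings and homeomorphisms below are PL.
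\begin{enumerate}
\item[(P1)] If $D$ is an $(m-1)$-ball in the boundary of an $m$-ball $B$, then the identity of $D$ extends to a homeomorphism $(B,D)\cong(D\times[0,1],D\times\{0\})$. The union of two $m$-balls meeting in such a $D$ is a ball.
\item[(P2)] (Disc theorem.) Two embeddings of an $m$-cube in the interior of a connected $m$-manifold differ, after possibly reflecting one coordinate of the cube, by a homeomorphism of the manifold that fixes its boundary.
\end{enumerate}

A \emph{box} is a product of $m$ bounded intervals with nonempty interiors. A \emph{block} is the image of a box under an embedding of its closure. We call a block
\begin{itemize}
\item \emph{neutral} if some interval is half-open;
\item \emph{positive} if all the intervals are open;
\item \emph{negative} if one interval is closed and the others are open.
\end{itemize}
Let $\chi$ be the additive Euler characteristic, which is $(-1)^j$ on an open $j$-simplex. The \emph{charge} $(-1)^m\chi$ of these three types is $0$, $1$ and $-1$, respectively.

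\begin{lem}\label{l-blocks}
{\rm(a)} A simple $m$-polytope with some closed facets deleted is a finite disjoint union of neutral, positive and negative $m$-dimensional blocks.

{\rm(b)} Let $Z\subseteq X$ be an $m$-dimensional block. If $Z$ is neutral or positive, then $\RR_{>0}Z$ is a finite disjoint union of half-open $(m+1)$-cones. If $Z$ is closed, the same holds for $\RR_{\ge0}Z$.
\end{lem}

\begin{proof}
(a) The open simplices of the barycentric subdivision correspond to chains of faces $F_0\subset\dots\subset F_l$. Those for which $F_0$ contains a given vertex $v$ form a cube $[0,1]^m$, with one coordinate $t_i$ for each edge at $v$. Here $t_i=1$ if and only if the $i$th edge lies in $F_0$, and the equations $t_i=0$ describe the facets of the polytope at $v$. Fix a generic linear height function, and assign each open simplex to the lowest vertex of $F_0$. Then $v$ receives its cube, minus the facets $t_i=1$ for the descending edges, and minus those facets $t_i=0$ that were deleted. This is a block.

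A closed square is the disjoint union of a smaller concentric open square and four trapezoids, arranged cyclically, each containing its two parallel sides and one of its other sides. The trapezoids are neutral blocks. Taking products, we can exchange two closed factors of a box for two open ones, at the cost of neutral blocks. This leaves only the three stated types.

(b) The facets missing from a neutral box include some facet but not the opposite one. Their union is an $(m-1)$-ball. Indeed, add them one at a time, beginning with that facet. By induction on $m$ each meets the union of the earlier ones in an $(m-2)$-ball, and (P1) applies. By (P1) again, there is a homeomorphism from a simplex to $\bar Z$ under which a neutral $Z$ corresponds to the simplex with one facet deleted. For a positive or closed block we delete all facets or none. Triangulate the simplex so that the homeomorphism is affine on each piece, and apply Lemma~\ref{l-cones}(a).
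\end{proof}

Now let $m\ge2$ and $V=(0,1)^{m-2}$. A \emph{site} on a block $Z$ is an embedded cube $[0,1]^{m-1}$ in the relative interior of one of the $2m$ facets of $\bar Z$. A site carries two \emph{patches},
\[
W^\circ=(0,1)\times V\qquad\text{and}\qquad W^\bullet=[0,1]\times V.
\]
Both are invariant under coordinate reflections. If the site lies in $Z$, then $Z$ can \emph{lose} a patch. Otherwise the site is disjoint from $Z$, and $Z$ can \emph{gain} a patch. Losing $W^\circ$ or gaining $W^\bullet$ raises the charge by one, and is called a \emph{raising move}. Gaining $W^\circ$ or losing $W^\bullet$ is a \emph{lowering move}.

\begin{lem}\label{l-patch}
Let $Z^*$ be obtained from a positive block $Z$ by a lowering move, from a negative block $Z$ by a raising move, or from a neutral block $Z$ by one move of each kind at disjoint sites. Then $Z^*$ is a finite disjoint union of neutral blocks. Moreover, each gained patch $W$ is the end $W\times\{0\}$ of one of these blocks, of the form $W\times[0,1)$, with $W\times(0,1)$ in the interior of $Z$.
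\end{lem}

\begin{proof}
A positive block can only gain, and $Z\cup W^\circ\cong W^\circ\times[0,1)$ by (P1).

In the other cases we first move the sites to standard positions. To do so, apply (P2) inside a ball in $\partial\bar Z$, extend by the identity over the rest of $\partial\bar Z$, and extend over $\bar Z$ by coning. Put $Q=(-5,5)^{m-1}$.

Let $Z$ be negative. If it loses $W^\circ$, we may take $Z=Q\times[0,1]$, with the patch at height $0$. Then
\[
Z^*=W^\circ\times(0,1]\ \sqcup\ (Q\setminus W^\circ)\times[0,1],
\]
and $Q\setminus W^\circ$ is a disjoint union of boxes, each with a factor $(-5,0]$ or $[1,5)$. If $Z$ gains $W^\bullet$, we may take $Z=[-5,5]\times Q$ and $W^\bullet=[0,1]\times V$, with $\bar V$ inside a facet of $\bar Q$. Then
\[
Z^*=[-5,0)\times Q\ \sqcup\ (1,5]\times Q\ \sqcup\ [0,1]\times(Q\cup V).
\]
Here $Q\cup V\cong V\times[0,1)$ by (P1), so the last piece is $W^\bullet\times[0,1)$.

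Let $Z$ be neutral. By the proof of Lemma~\ref{l-blocks}(b) we may take $Z=\bar Q\times[0,1)$. Gained patches lie inside the top facet. Lost patches lie inside the complementary ball of $\partial\bar Z$, and can be moved into the bottom facet. If one patch is lost and one is gained, they are of the same type $W$. Place one above the other, so that
\[
Z^*=(\bar Q\setminus W)\times[0,1)\ \sqcup\ W\times(0,1].
\]
If both are lost or both are gained, they are of different types. Apply (P2) twice, first reflecting $\bar Q$ if necessary when $m=2$, to place them at $W^\circ=(0,1)\times V$ and $W^\bullet=[2,3]\times V$. Put $H=[1,2)\times V$ and $U=(0,3]\times V$. Then $Z^*$ is the disjoint union of $(\bar Q\setminus U)\times[0,1)$ and
\begin{align*}
&(W^\circ\sqcup W^\bullet)\times(0,\tfrac12]\ \sqcup\ H\times[0,\tfrac12]\ \sqcup\ U\times(\tfrac12,1)&&\text{if both are lost,}\\
&(W^\circ\sqcup W^\bullet)\times(\tfrac12,1]\ \sqcup\ H\times(\tfrac12,1)\ \sqcup\ U\times[0,\tfrac12]&&\text{if both are gained.}
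\end{align*}
The sets $\bar Q\setminus W$ and $\bar Q\setminus U$ are disjoint unions of boxes, and every displayed product has a half-open factor.
\end{proof}

We come to the main result of this section. Given $M$ and $d$, a \emph{facet} of $M$ is a $d$-set $G$ with $M_G\ne0$, and a \emph{ridge} is any $(d-1)$-set.

\begin{thm}\label{t-cancel}
Let $d\ge3$, and let $M$ be squarefree, with $M_\sigma=0$ if $\sigma=\emptyset$ or $|\sigma|>d$. Suppose that:
\begin{enumerate}
\item every link $M^v$ has a $(d-1)$-frame;
\item for every ridge $\rho$, the map $M_\rho\to\bigoplus_{G\supset\rho}M_G$ is injective;
\item for every nonempty proper subset $\mathcal G$ of the set of facets, the image of some $M_\rho$ is not stable under the projection onto the summands with $G\in\mathcal G$;
\item $\sum_\sigma(-1)^{d-|\sigma|}\dim M_\sigma\ge0$.
\end{enumerate}
Then $M$ has a $d$-frame.
\end{thm}

\begin{proof}
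Put $m=d-1$. A \emph{block frame} is a frame over $X$ by neutral, positive and negative $m$-dimensional blocks, each contained in an $m$-dimensional face of $X$. By Lemma~\ref{l-blocks}(b), and since $M_\emptyset=0$, it suffices to find one with no negative block. The total charge of any block frame is
\begin{equation}\label{e-charge}
(-1)^m\sum_{\sigma\ne\emptyset}(-1)^{|\sigma|-1}\dim M_\sigma,
\end{equation}
which is nonnegative by (4).

\smallskip
\emph{Step 1: block frames exist.}
Fix frames of the links, and then choose generic positive weights $w_1,\dots,w_n$. Let $X_v$ be the set of $x\in X$ for which $v$ is the least index maximizing $w_vx_v$. These sets partition $X$. On $X_v$ use the projective coordinates $y_u=x_u/x_v$, for $u\ne v$, so that $M_x=M^v_y$. Intersecting the cones of the frame of $M^v$ with $X_v$ gives a frame over $X_v$.

Each such cone $K$ lies in an $m$-dimensional coordinate subspace, since its section is nowhere zero. In the coordinates $c_j$ of $K$, the intersection is the bounded set defined by $c_j\ge0$ and $y_u\le w_v/w_u$, with some inequalities strict. A dependence among the linear parts of the inequalities that are tight at a point would give one of finitely many nontrivial linear relations among the numbers $1/w_u$. Genericity excludes this. So the intersection is a simple $m$-polytope with some facets deleted, and Lemma~\ref{l-blocks}(a) applies.

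\smallskip
\emph{Step 2: the graph of a block frame.}
Triangulate $X$ so that all faces of the closures of the blocks are subcomplexes. A \emph{chamber} is an open $m$-simplex in an $m$-dimensional face of $X$, and a \emph{wall} is an open $(m-1)$-face of a chamber. Sections are constant on open simplices.

Let $\omega$ be a wall in the boundary of a block $Z$ with section $s$. Exactly one chamber $\kappa$ of $Z$ is adjacent to $\omega$. We say that $Z$ \emph{owns} $\omega$ if $\omega\subseteq Z$. We say that $Z$ \emph{accepts} $\omega$ if it does not own $\omega$, and the image of some vector of $M_\omega$ has a nonzero coefficient of $s$ in the frame's basis of $M_\kappa$. If $\omega$ is interior to an $m$-dimensional face of $X$, then $M_\omega=M_\kappa$, so $Z$ either owns or accepts it. Let $\Gamma$ be the graph on the blocks in which two blocks are adjacent if one owns a wall that the other accepts. It does not depend on the triangulation.

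Choose a block frame with the fewest negative blocks and, subject to this, with the fewest components of $\Gamma$.

\smallskip
\emph{Step 3: $\Gamma$ is connected.}
An interval can be cut at any interior point into a half-open interval and an interval of the original type. So a block can be cut along any coordinate hyperplane of its box into a neutral block and a block of the original type. The two parts are adjacent in the new graph, and each former neighbor is adjacent to one of them. Thus a cut increases neither the number of negative blocks nor the number of components.

Suppose that two blocks share a chamber. By (P2) we can reparametrize both so that one small cube in that chamber is a coordinate cube for each of them. Cut both blocks through the same middle hyperplane of this cube. A part of the first block then owns a wall that a part of the second accepts. By minimality, the two blocks were already in the same component.

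Next consider two chambers adjacent along a wall $\omega$ interior to a facet $G$. If no block contains both, then $2\dim M_G$ blocks contain one of them. Exactly half of these blocks own $\omega$ and the rest accept it, so they all lie in one component. It follows that all blocks in $G$ lie in one component.

Let $\mathcal G$ be the set of facets whose blocks lie in a given component. Let $\omega$ be a wall whose points have support a ridge $\rho$. The blocks containing a chamber adjacent to $\omega$ give a basis of $\bigoplus_{G\supset\rho}M_G$, and exactly $\dim M_\rho$ of them own $\omega$. The image of $M_\rho$ lies in the span of the basis vectors of the blocks that own or accept $\omega$. If some block accepts $\omega$, then $M_\rho\neq0$ and all these blocks lie in one component. The projection in (3) then acts on the image as zero or as the identity. If no block accepts $\omega$, then by (2) the image equals the span of the basis vectors of the owners. In both cases the image is stable. By (3), $\mathcal G$ contains every facet.

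\smallskip
\emph{Step 4: cancellation.}
Suppose there is a negative block. Since \eqref{e-charge} is nonnegative, there is also a positive one. Let $Z_0,\dots,Z_l$ be a shortest path in $\Gamma$ from a positive block to a negative block. Then $Z_1,\dots,Z_{l-1}$ are neutral.

For each edge of the path, take a wall $\omega$ that one end owns and the other accepts, and choose a site in $\omega$. Make these sites pairwise disjoint. On the edge $Z_{j-1}Z_j$, transfer a patch $W$ from the owner to the acceptor. Use $W^\circ$ if $Z_j$ is the owner, and $W^\bullet$ if $Z_{j-1}$ is. This is a lowering move for $Z_{j-1}$ and a raising move for $Z_j$. By Lemma~\ref{l-patch}, all the modified sets split into neutral blocks.

We must supply sections. Consider one transfer. Let $s$ and $s'$ be the sections of the owner and the acceptor, and let $\kappa$ be the acceptor's chamber at $\omega$. The coefficient of $s$ at $\omega$ and the coefficient of $s'$ at $\kappa$ are nonzero linear functionals on $M_\omega$. No vector space is the union of two proper subspaces, so both functionals are nonzero on some $\eta\in M_\omega$. Cut the block $W\times[0,1)$ of Lemma~\ref{l-patch} into the neutral blocks $W\times[0,\eps)$ and $W\times[\eps,1)$. Take $\eps$ so small that $W\times(0,\eps)\subseteq\kappa$, and that the sets $W\times[0,\eps)$ for the different transfers are disjoint. Give $W\times[0,\eps)$ the section defined by $\eta$. Every other new block is contained in the $Z_j$ from which it came, and inherits its section.

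At points of $W$, the basis changes only in that $\eta$ replaces $s$. At points of $W\times(0,\eps)$, the image of $\eta$ replaces $s'$. By the choice of $\eta$ these are still bases, and nothing changes at other points. We have obtained a block frame with one negative block fewer, a contradiction.
\end{proof}

\section{The Decomposition Theorem}

We first treat squarefree Cohen--Macaulay modules.

\begin{thm}\label{t-cm}
Let $M$ be squarefree, with $\depth M\ge d$ and $M_\sigma=0$ for $|\sigma|>d$. Then $M$ has a $d$-frame.
\end{thm}

\begin{proof}
We use induction on $d$. For $d=0$, attach the cone $\{0\}$ to each vector of a basis of $M_\emptyset$. Let $d\ge1$. By \eqref{e-depth}, the map $M_\tau\to\bigoplus_{v\notin\tau}M_{\tau\cup\{v\}}$ is injective for $|\tau|<d$. Hence every $M_\tau$ embeds in the sum of the $M_G$ over the facets $G\supseteq\tau$.

We may assume that $M_\emptyset=0$. Indeed, the dual of $M_\emptyset$ has a basis of functionals $\phi_i$, each of which factors through some $M_{G_i}$. They define a homomorphism
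\[
M\longrightarrow\bigoplus_i k[\mb x]/(x_v:v\notin G_i).
\]
It is bijective in degree zero, and therefore surjective. The target has depth $d$, so the kernel $M'$ has depth at least $d$, and $M'_\emptyset=0$. Let $(\eta_i)$ be the basis dual to $(\phi_i)$. A $d$-frame of $M'$, together with the closed cones $\RR^{G_i}_{\ge0}$ carrying the sections defined by the $\eta_i$, is a $d$-frame of $M$.

For $d=1$, use the open rays with bases of the spaces $M_{\{v\}}$.

For $d=2$, choose a basis $\mathcal B_G$ of each $M_G$. By \eqref{e-depth}, the differential $\bigoplus_vM_{\{v\}}\to\bigoplus_GM_G$ is injective. Take the Laplace expansion of a nonzero maximal minor along the groups of columns $M_{\{v\}}$. A nonzero term gives pairwise disjoint sets $\mathcal B_v\subseteq\bigsqcup_{G\ni v}\mathcal B_G$ whose coordinate functionals form a basis of the dual of $M_{\{v\}}$. Let $(\eta_\beta)_{\beta\in\mathcal B_v}$ be the dual basis of $M_{\{v\}}$. For $\beta\in\mathcal B_v\cap\mathcal B_G$, parametrize the edge $G$ of $X$ by $[0,1]$, with $v$ at $0$. Use the interval $[0,\frac13)$ with the vector $\eta_\beta$, and the interval $[\frac13,1)$ with the vector $\beta$. For each remaining $\beta\in\mathcal B_G$, use the open edge with the vector $\beta$. At an interior point of $G$, the resulting vectors differ from $\mathcal B_G$ by a unitriangular matrix. So the cones over these intervals form a $2$-frame.

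For $d\ge3$ we may also assume that $M$ is indecomposable, and we check the hypotheses of Theorem~\ref{t-cancel}. Condition (1) holds by induction, and (2) was shown above. The sum in (4) equals $\dim H^d(\mathcal C_\emptyset)$, by \eqref{e-depth}. Suppose that (3) fails for $\mathcal G$. Then the projection defines compatible idempotent endomorphisms of the $M_\sigma$ with $|\sigma|\ge d-1$. For $|\tau|\le d-2$, \eqref{e-depth} gives
\[
M_\tau=\ker\bigl(\mathcal C_\tau^{\,|\tau|+1}\to\mathcal C_\tau^{\,|\tau|+2}\bigr).
\]
By descending induction on $|\tau|$, the idempotents extend compatibly to all $M_\tau$. The result is an idempotent endomorphism of $M$ other than $0$ and $1$, contrary to indecomposability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Let $\depth M\ge t$. By Proposition~\ref{p-sqf} we may assume that $M$ is squarefree. The spaces $M_\sigma$ with $|\sigma|>t$ form a submodule $M'$. It is $t$-decomposable: take a basis of each such $M_\sigma$, with the variables indexed by $\sigma$. The complexes $\mathcal C_\tau$ of $M/M'$ agree with those of $M$ up to degree $t$, so $\depth M/M'\ge t$ by \eqref{e-depth}. Theorem~\ref{t-cm} and Lemma~\ref{l-frame} show that $M/M'$ is $t$-decomposable. Lift the elements $\eta_i$ of such a decomposition to homogeneous elements of $M$, and adjoin the decomposition of $M'$.
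\end{proof}

\section{Examples and Applications}

Taking Hilbert series in Theorem~\ref{t-main} gives a positivity statement valid for every multigrading.

\begin{cor}
The multigraded Hilbert series of a module of depth $t$ is a finite sum of terms $\mb x^\delta/\prod_{j=1}^{s}(1-\mb x^{v_j})$, with $s\ge t$ and $v_j\in\NN^n\setminus\{0\}$. For a Cohen--Macaulay module, every term has $s=t$.
\end{cor}

In a monoid algebra, every homogeneous element is a scalar multiple of a monomial. So Theorem~\ref{t-main} also has the following purely combinatorial consequence, in which no normality is assumed.

\begin{cor}
Let $S\subseteq\NN^n$ be a finitely generated monoid, and let $T\subseteq\ZZ^n$ be a finite union of translates of $S$. If the $k[S]$-module spanned by $T$ has depth $t$ for some field $k$, then $T$ is a finite disjoint union of translates of free submonoids of $S$ of rank at least $t$.
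\end{cor}

Theorem~\ref{t-dio} shows that the R-property can be explained one free monoid at a time, whether or not the hypotheses of the monster reciprocity theorem hold.

\begin{cor}
Suppose that $A$ has rank $r$ and that $\bar E(\mb 0)\ne\emptyset$, so that $d=n-r$. Then \eqref{e-sys} has the R-property if and only if there is a free decomposition \eqref{e-free}, with all ranks equal to $d$, such that
\[
\bar E(-\mb b)=\bigsqcup_i\,(-\delta_i+\PP v_{i1}+\dots+\PP v_{id}).
\]
\end{cor}

\begin{proof}
Any free decomposition with all ranks equal to $d$ gives
\begin{equation}\label{e-term}
E^*(\mb x;\mb b)=\sum_i\mb x^{-\delta_i}\prod_{j=1}^d\frac{\mb x^{v_{ij}}}{1-\mb x^{v_{ij}}}.
\end{equation}
The R-property says that $E^*(\mb x;\mb b)=\bar E(\mb x;\mb b)$. If it holds, Theorem~\ref{t-dio} provides such a decomposition, and comparing coefficients in \eqref{e-term} gives the partition of $\bar E(-\mb b)$. The converse is immediate from \eqref{e-term}.
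\end{proof}

\begin{exa}
Consider the equation $\alpha_1+\dots+\alpha_d-\alpha_{d+1}=1$, with $d\ge2$. Forgetting the last coordinate identifies its solution set with $\NN^d\setminus\{0\}$. The associated module is the maximal ideal of a polynomial ring. It has depth $1$, and the best rank attainable with variables as generators is $\lceil d/2\rceil$ \cite{Biro}. With $y_i=x_ix_{d+1}$ we find
\[
E^*(\mb x;1)=x_{d+1}\Bigl(\prod_{i=1}^d\frac{y_i}{1-y_i}-(-1)^d\Bigr).
\]
The R-property fails for every $d$. By Theorem~\ref{t-dio}, the best rank in a free decomposition is $d$ when $d$ is odd, and $d-1$ when $d$ is even.

For $d=3$, put $f_i=(2,2,2)-e_i$, with indices modulo $3$. Then $\RR^3_{\ge0}\setminus\{0\}$ is the disjoint union of the open cone on $f_1,f_2,f_3$ and the six cones
\[
\RR_{>0}e_i+\RR_{\ge0}e_{i+1}+\RR_{\ge0}f_{i+2},\qquad
\RR_{>0}f_{i+1}+\RR_{\ge0}e_i+\RR_{\ge0}f_{i+2}.
\]
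This is the cyclic arrangement used in the proof of Lemma~\ref{l-blocks}(a), drawn on a triangle.
\end{exa}

\section{Linear Inhomogeneous Diophantine Systems}

This section proves Theorem~\ref{t-dio}. If $d=0$ then $E(\mb b)$ is finite and the theorem is clear, so let $d\ge1$. For $J\subseteq[n]$ put
\[
C_J=\{v\in C: v_j>0\text{ for all }j\in J\}.
\]
This set is open in $C$ and is a union of relatively open faces. If it is nonempty, it contains the relative interior of $C$. Call $J$ \emph{realizable} if $J=\{j:\gamma_j<0\}$ for some $\gamma\in\ZZ^n$ with $A\gamma=\mb b$.

The first lemma says that, within a residue class, an inhomogeneous system looks like a homogeneous one with some strict inequalities.

\begin{lem}\label{l-coset}
There is $N\ge1$ with the following property. For every coset $\Lambda$ of $N\ZZ^n$ in $\ZZ^n$ that meets $E(\mb b)$, there are $p\in\RR^n$ and a realizable $J$ such that
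\[
E(\mb b)\cap\Lambda=(p+C_J)\cap\Lambda .
\]
\end{lem}

\begin{proof}
Let $A_1,\dots,A_n$ be the columns of $A$, and let $Y=A[0,1]^n$. Choose $N$ so large that every integer point within distance $|\mb b|/N$ of $Y$ lies in $Y$. Require also that $N$ annihilate the torsion of $\ZZ^r/\sum_{i\notin I}\ZZ A_i$ for every $I\subseteq[n]$.

Write $\Lambda=c+N\ZZ^n$ with $0\le c_i<N$. Since $\Lambda$ contains a solution, $(Ac-\mb b)/N$ is an integer point. It is within $|\mb b|/N$ of $Y$, so it equals $Az$ for some $z\in[0,1]^n$. Put $p=c-Nz$, so that $Ap=\mb b$, and let $I=\{i:z_i\in\{0,1\}\}$.

The integer vector $\mb b-\sum_{i\in I}p_iA_i$ lies in the real span of the $A_i$ with $i\notin I$, and it is congruent modulo $N$ to $\sum_{i\notin I}c_iA_i$. Its class in $\ZZ^r/\sum_{i\notin I}\ZZ A_i$ is thus a torsion element divisible by $N$, and so it is zero. Hence there is $\gamma\in\ZZ^n$ with $A\gamma=\mb b$ and $\gamma_i=p_i$ for $i\in I$. Let $J=\{j:\gamma_j<0\}$.

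Let $\alpha\in\Lambda$. If $z_i=0$, then $i\notin J$, and $\alpha_i\ge0$ is equivalent to $\alpha_i\ge p_i$. If $z_i=1$, then $i\in J$, and $\alpha_i\ge0$ is equivalent to $\alpha_i>p_i$. If $0<z_i<1$, all three inequalities are equivalent. The lemma follows.
\end{proof}

Let $K\subseteq C$ be a rational half-open cone, with generators $v_j$ chosen in $N\ZZ^n$. Then $(p+K)\cap\Lambda$ is a finite disjoint union, possibly empty, of translates of $\sum_j\NN v_j$. So it remains to partition the sets $C_J$ into rational half-open cones of large dimension.

\begin{lem}\label{l-corank}
Every $C_J$ is a finite disjoint union of rational half-open cones of dimension at least $d-1$.
\end{lem}

\begin{proof}
We first show, for $e\ge2$, that $\RR^e_{>0}\cup\{0\}$ is such a union with dimensions at least $e-1$. Identify a cross-section of $\RR^e_{\ge0}$ with $[0,3]^{e-1}$ by a PL homeomorphism. Cut its interior into $3^{e-1}$ boxes, using the intervals $(0,1)$, $[1,2]$ and $(2,3)$. Give the origin to the central closed box. Split the other boxes by Lemma~\ref{l-blocks}(a), and split each negative block into a neutral block and a positive block of one dimension less. Lemmas~\ref{l-blocks}(b) and~\ref{l-cones}(b) now give the claim.

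Suppose that $C_J\ne\emptyset$, and triangulate $C$ rationally. The part of $C_J$ on the boundary of $C$ is a union of relatively open simplicial cones. Those of dimension $d-1$ need no treatment. Let $\tau_1,\dots,\tau_s$ be the others. A stellar subdivision of all maximal cones at rational interior rays at least doubles the number of maximal cones containing each $\tau_i$. After $s$ such rounds, we can choose distinct maximal cones $\sigma_i\supseteq\tau_i$.

By Lemma~\ref{l-cones}(a), the relative interior of $C$ is partitioned into half-open versions of the maximal cones. Each of these splits into its relative interior and half-open $(d-1)$-cones, by sorting its other points according to their first vanishing coordinate. Finally, the union of $\tau_i$ and the relative interior of $\sigma_i$ has the form $\RR_{>0}^{d-e}\times(\RR^e_{>0}\cup\{0\})$ with $e\ge2$, and the first paragraph applies to it.
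\end{proof}

For the full rank case, we use Theorem~\ref{t-cancel} on modules that need not be Cohen--Macaulay. Let $\Delta$ be a triangulated PL ball or sphere of dimension $d-1$. Let $\Phi\subseteq\Delta$ be an upper set that contains all facets, and all ridges lying in two facets. Let $k[\Phi]$ be the squarefree module that is $k$ on $\Phi$ and zero elsewhere, with identity maps between its nonzero components. For $\tau\in\Delta$ put
\[
q(\tau)=\sum_{\tau\subseteq\sigma\in\Phi}(-1)^{d-|\sigma|}.
\]

\begin{lem}\label{l-ball}
If $q(\tau)\ge0$ for all $\tau\in\Delta$, then $k[\Phi]$ has a $d$-frame.
\end{lem}

\begin{proof}
If $\emptyset\in\Phi$, then $k[\Phi]$ is the Stanley--Reisner ring of a ball or sphere. It is Cohen--Macaulay by Reisner's theorem \cite[Chapter~5]{BH}, and Theorem~\ref{t-cm} applies. So let $\emptyset\notin\Phi$, and use induction on $d$. For $d=1$, take the open rays.

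For $d=2$, the complex $\Delta$ is a cycle or a path. In the second case, $q(\emptyset)\ge0$ says that at most one endpoint belongs to $\Phi$. So the edges can be oriented in such a way that each vertex in $\Phi$ is the tail of exactly one edge. Attach each such vertex to that edge.

For $d\ge3$ we apply Theorem~\ref{t-cancel}. The links of the vertices of $\Delta$ inherit the hypotheses, which gives (1). Condition (2) is clear, and (4) is the inequality $q(\emptyset)\ge0$. Any two facets of $\Delta$ are connected by a chain of facets with consecutive ones sharing a ridge. So, given $\mathcal G$ as in (3), some ridge lies in two facets, exactly one of which is in $\mathcal G$. The image at this ridge is the diagonal of $k^2$, which is not stable under a coordinate projection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-dio}]
The first statement follows from Lemmas~\ref{l-coset} and~\ref{l-corank}. If all ranks equal $d$, then \eqref{e-term} holds and shows that $E^*(\mb x;\mb b)$ has nonnegative coefficients.

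Conversely, assume that these coefficients are nonnegative. Let $J$ be realized by $\gamma$, with $C_J\ne\emptyset$. Take a rational triangulation of $C$, with underlying simplicial complex $\Delta$. Let $\Phi$ consist of the faces whose relatively open cones lie in $C_J$. Then $\Delta$ and $\Phi$ are of the kind described before Lemma~\ref{l-ball}. For an integer $T>\max_i|\gamma_i|$ we have
\[
E(\mb b)\cap(\gamma+T\ZZ^n)=\gamma+T(C_J\cap\ZZ^n).
\]
Let $F_\sigma$ and $F^\circ_\sigma$ be the generating functions of the lattice points in the closed and in the relatively open cone of $\sigma$. The part of $E(\mb x;\mb b)$ with exponents congruent to $\gamma$ modulo $T$ is then $\mb x^\gamma\sum_{\sigma\in\Phi}F^\circ_\sigma(\mb x^T)$, where $\mb x^T=(x_1^T,\dots,x_n^T)$.

A residue class of exponents can be extracted from a rational function by averaging over roots of unity. Under $\mb x\mapsto\mb x^{-1}$, the average for the class $\gamma$ becomes the average for the class $-\gamma$. Reciprocity for a simplicial cone \cite{St74} gives $F^\circ_\sigma(\mb x^{-1})=(-1)^{|\sigma|}F_\sigma(\mb x)$. So the part of $E^*(\mb x;\mb b)$ with exponents congruent to $-\gamma$ is
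\[
\mb x^{-\gamma}\sum_{\sigma\in\Phi}(-1)^{d-|\sigma|}F_\sigma(\mb x^T).
\]
If $v$ is a lattice point in the relatively open cone of $\tau\in\Delta$, the coefficient of $\mb x^{Tv-\gamma}$ here is $q(\tau)$. Hence $q(\tau)\ge0$ for all $\tau$.

By Lemmas~\ref{l-ball} and~\ref{l-frame}, $k[\Phi]$ has a $d$-frame with rational cones. Since its nonzero components are one-dimensional, these cones partition the set of points whose support belongs to $\Phi$. Each of them lies in the coordinate cone of one facet of $\Delta$. Sending the unit vectors to the ray generators of the triangulation therefore yields a partition of $C_J$ into rational half-open $d$-cones. By Lemma~\ref{l-coset} and the paragraph after it, $E(\mb b)$ has a free decomposition with all ranks equal to $d$.
\end{proof}

\end{document}
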